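\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb,epigraph}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\opt}{\mathrm{opt}}
\newcommand{\rev}{\mathrm{rev}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{An Approximation Scheme for Optimal Auctions\\ in Affiliated Markets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study dominant-strategy, ex-post individually rational auctions for one item when the bidders' values are affiliated. We prove that the $k$-lookahead auction extracts a $1-O(\sqrt{\log k/k})$ fraction of the optimal revenue. We assume no regularity, no symmetry and no bound on the strength of the correlation. This gives a polynomial-time approximation scheme in the oracle model, where the best guarantee known for these distributions was $\frac{e}{e+1}$.

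Dobzinski and Uziely showed that losing a single weak bidder can cost a constant fraction of the revenue, and asked whether this happens for practical distributions. Our result shows that it does not happen under affiliation. The main step is a theorem in the spirit of Bulow and Klemperer: with many affiliated bidders, a seller who is obliged to sell the item loses almost nothing.
\end{abstract}

\epigraph{\itshape ``A time to keep, and a time to cast away.''}{--- Ecclesiastes 3:6}

\section{Introduction}

Can a seller who faces correlated bidders get close to the optimal revenue in polynomial time? The natural candidate is the \emph{$k$-lookahead auction}. It rejects all but the $k$ highest bidders, uses the rejected bids to update its beliefs, and runs the optimal auction on the bidders who remain. Its running time is polynomial for every fixed $k$, and for independent values its revenue approaches the optimum as $k$ grows.

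Dobzinski and Uziely \cite{DU} showed that this fails for general distributions. In their market, removing one bidder whose value is fixed and always lowest reduces the revenue to about $\frac{e}{e+1}$ of what it was, however many bidders remain. Their construction hides the right price for the top bidder in a modular sum of the other values. They asked whether a low-value bidder can matter this much under practical distributions.

We answer the question for \emph{affiliated} values, the standard model of correlation in auction theory since Milgrom and Weber \cite{MW}. The class includes independent values, values that are independent given a common factor with monotone likelihood ratios, and ferromagnetic graphical models on arbitrary graphs. It allows perfect correlation, heavy tails and highly irregular conditional distributions.

\vspace{0.1in}\noindent\textbf{Theorem (informal):} For every finitely supported affiliated distribution over the values of $n$ bidders:
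\begin{itemize}
\item The $k$-lookahead auction extracts a $1-O(\sqrt{\log k/k})$ fraction of the optimal revenue. Hence for every fixed $\varepsilon>0$ a polynomial-time truthful in expectation auction extracts a $1-\varepsilon$ fraction.
\item Removing a weak bidder costs an $O(\sqrt{\log n/n})$ fraction of the revenue.
\item Some truthful auction sells the item at every profile and still extracts a $1-O(\sqrt{\log n/n})$ fraction of the optimal revenue.
\end{itemize}

The third statement implies the other two. It also explains them. A weak bidder is useful because he takes the item when the others refuse their prices. Under affiliation, one of the existing bidders can do this job at little cost.

The revenue bounds also hold when both auctions are required to be deterministic, although we claim polynomial running time only for randomized auctions. Affiliation cannot be relaxed to the weaker positive dependence notion of association. The loss of the $k$-lookahead auction can be $\frac1{k+1}$ even for independent values, and we leave open where between $1/k$ and $\sqrt{\log k/k}$ the truth lies. Our constants are not optimized, so the bounds are informative only for large $k$.

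\subsection*{Connection to Previous Work}

Ronen \cite{Ronen} introduced lookahead auctions. He proved a guarantee of $\frac12$ for arbitrary distributions and a loss of $O(1/k)$ for independent ones. Dobzinski, Fu and Kleinberg \cite{DFK} implemented the $k$-lookahead auction by linear programming and proved a guarantee of $\frac{2k-1}{3k-1}$. Chen, Hu, Lu and Wang \cite{CHLW} improved this to $\frac{e^{1-1/k}}{1+e^{1-1/k}}$, and \cite{DU} showed that the limit $\frac e{e+1}$ is tight. These algorithms work in the \emph{oracle model}, where the distribution may have exponentially large support and is accessed by queries. Ronen and Saberi \cite{RS} obtained ratios close to $1$ when the dependence between the values is bounded, a restriction that affiliation does not impose. The optimal deterministic auction is NP-hard to approximate within some constant \cite{PP,CKK}.

For affiliated values, Myerson's theory \cite{Myerson} extends if the conditional distributions are \emph{regular}; see Chung and Ely \cite{CE} and Roughgarden and Talgam-Cohen \cite{RT}. Ironing does not remove this assumption. As one bidder moves through an ironed interval, the virtual values of his competitors change, so his allocation need not be constant on the interval. Li \cite{Li} and Chawla, Fu and Karlin \cite{CFK} give constant approximations in broader settings. To our knowledge, no polynomial-time guarantee above $\frac e{e+1}$ was known for all affiliated distributions.

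We borrow several ideas. Comparing with an auction that always sells, and giving the unsold item to a designated bidder, come from Bulow and Klemperer \cite{BK} and Kirkegaard \cite{Kirkegaard}. We use the marginal profit contributions of Papadimitriou and Pierrakos \cite{PP}. Raising thresholds to restore monotonicity also appears in the empirical work of Guo, Liu and Conitzer \cite{GLC}. Coupling samples by exponential clocks is a standard rounding device \cite{BNS}. Our main tool is a concentration inequality for the conditional quantiles of an affiliated vector (Lemma \ref{lem:conc}). It is a nonlinear analogue of the fact that the inverse covariance matrix of an affiliated Gaussian has nonpositive off-diagonal entries.

\section{Preliminaries}

There is one item and a set $N=\{1,\dots,n\}$ of bidders. The value of bidder $i$ lies in a finite set $V_i\subset[0,\infty)$, and the profile $v$ is drawn from a distribution $f$ on $V=\prod_iV_i$. As in \cite{DU}, mechanisms are ex-post individually rational and truthful in expectation, for all bids of the other bidders.

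An \emph{allocation rule} is a map $x:V\to[0,1]^n$ such that $\sum_ix_i(v)\le1$ and each $x_i$ is nondecreasing in $v_i$. It is \emph{deterministic} if its entries are in $\{0,1\}$, and it \emph{always sells} if $\sum_ix_i(v)=1$ for all $v\in V$. Let $\Delta x_i(v)$ be the increase of $x_i$ from the preceding element of $V_i$ to $v_i$, where $x_i=0$ below $\min V_i$. The revenue from posting the price $t$ to bidder $i$ at $v_{-i}$ is
\[
r_i(t,v_{-i})=t\sum_{t'\ge t}f(t',v_{-i}).
\]

\begin{proposition}[\cite{Myerson}]\label{prop:pay}
The allocation of a truthful mechanism is an allocation rule. Every allocation rule $x$ is implemented by the payments $\sum_{t\le v_i}t\,\Delta x_i(t,v_{-i})$, and no truthful, ex-post individually rational implementation charges more. The resulting revenue is $\rev(x)=\sum_i\sum_v\Delta x_i(v)\,r_i(v)$.
\end{proposition}

Throughout, fix one of two classes: all allocation rules, or the deterministic ones. Let $\opt$ be the maximum revenue in that class.

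Rank the bidders by value, breaking ties by index. A \emph{cell} consists of all profiles that share the set $K$ of the top $k$ bidders and the values $v_{-K}$. Each cell is a product of upper segments of the sets $V_i$, $i\in K$. On each cell, the $k$-lookahead auction runs an optimal rule of the class for the bidders in $K$ and the conditional distribution. This is an allocation rule, since a member of $K$ who raises his bid stays in the same cell.

A function $g\ge0$ on a product of finite chains is \emph{log-supermodular} if $g(v\vee w)g(v\wedge w)\ge g(v)g(w)$ for all $v,w$. The values are \emph{affiliated} if $f$ is log-supermodular.

\begin{proposition}\label{prop:closure}
Log-supermodularity is preserved by taking products, restricting to a product of subsets, summing over a coordinate, and maximizing over a coordinate.
\end{proposition}

For sums this is a theorem of Karlin and Rinott \cite{KR}. The other cases follow directly from the definition.

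For positive functions $\alpha,\beta$ on a finite chain, write $\alpha\preceq\beta$ if $\beta/\alpha$ is nondecreasing, and let $|\alpha|=\sum_w\alpha(w)$. If $\alpha\preceq\beta$, then $\beta/|\beta|$ stochastically dominates $\alpha/|\alpha|$.

\section{Affiliated Markets Have a Vanishing Revenue Loss}

Let $\varepsilon_n=25\sqrt{\ln n/n}$.

\begin{theorem}\label{thm:sell}
For $n\ge2$ bidders with affiliated values, some rule in the class always sells and has revenue at least $(1-\varepsilon_n)\opt$.
\end{theorem}

We first derive the consequences.

\begin{theorem}\label{thm:look}
For affiliated values and $2\le k<n$, the $k$-lookahead auction has revenue at least $(1-\varepsilon_k)\opt$.
\end{theorem}

\begin{proof}
Fix a cell of positive probability, with top set $K$, and let $c$ be the highest value outside $K$. Conditioned on the cell, the shifted values $v_i-c$, $i\in K$, are nonnegative and affiliated. Let $G$ be their optimal revenue. Theorem \ref{thm:sell} gives a rule that always sells and earns at least $(1-\varepsilon_k)G$ from the shifted values. The same rule earns at least $c+(1-\varepsilon_k)G$ from the true values.

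Now let $x$ be optimal for the whole market. Its restriction to the cell and to $K$ is an allocation rule, whose payments in Proposition \ref{prop:pay} are at least those of $x$. So a bidder $i\in K$ pays at most $c\,x_i(v)$ plus his payment under the restricted rule with shifted values. A bidder $i\notin K$ pays at most $c\,x_i(v)$. The conditional revenue of $x$ is therefore at most $c+G$. Average over the cells.
\end{proof}

\begin{corollary}\label{cor:main}
Let the values be affiliated.
\begin{enumerate}
\item Suppose that $n\ge3$ and that bidder $n$ is \emph{weak}: his value is fixed and below all the others. Removing him decreases the optimal revenue by at most an $\varepsilon_{n-1}$ fraction.
\item Suppose that $|V_i|\le m$ for all $i$ and that an oracle evaluates $f$. For every $\varepsilon\in(0,\frac12)$, a truthful in expectation, ex-post individually rational mechanism extracts a $1-\varepsilon$ fraction of the optimal revenue, in time polynomial in $n$, the bit length of the numbers, and $m^{O(\varepsilon^{-2}\log(1/\varepsilon))}$.
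\end{enumerate}
\end{corollary}

\begin{proof}
In the first part, the $(n-1)$-lookahead auction has a single cell and is the optimal auction of the smaller market. For the second part, choose $k=O(\varepsilon^{-2}\log(1/\varepsilon))$ with $\varepsilon_k\le\varepsilon$. Query $f$ on the cell of the submitted bids, or on all of $V$ if $n\le k$. As in \cite{DFK}, an optimal rule on the cell solves a linear program with at most $km^k$ variables. We solve it by a deterministic algorithm whose input depends only on the cell.
\end{proof}

The next proposition, proved in the appendix, treats a second common model of correlation and marks the limits of Theorem \ref{thm:look}.

\begin{proposition}\label{prop:extra}
\leavevmode
\begin{enumerate}
\item Suppose that $f$, not necessarily affiliated, is a product of factors and each bidder shares factors with at most $D$ others. Then the $k$-lookahead auction has revenue at least $(1-\frac{D+1}k)\opt$.
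\item For independent values, the ratio of the $k$-lookahead auction can be arbitrarily close to $\frac k{k+1}$.
\item For every $k\ge2$ and $\varepsilon>0$, there is a countably supported \emph{associated} distribution, meaning that any two increasing events are nonnegatively correlated, for which the ratio is below $\frac e{e+1}+\varepsilon$.
\end{enumerate}
\end{proposition}

We turn to Theorem \ref{thm:sell}, beginning with the idea. We appoint a bidder $j$ as the \emph{sink}, who gets the item whenever nobody else buys it. This is truthful as long as the total allocation of the others never increases with $v_j$. To arrange that, we replace $v_j$ by a fresh sample from its conditional distribution and run the optimal auction on the resulting profile. The outcome only determines the lowest price that each bidder may be offered. His actual price is then optimized using the true $v_j$, and by affiliation it increases with $v_j$.

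The difficulty is that the sample depends on the other bids, so a winner $i$ may change it by raising his bid. We keep his offer only if the sample stays the same. To bound the resulting loss we assign a \emph{score} to each bidder, which measures how high his value is given all the other values. Raising $v_i$ lowers every other score, and the drop in the score of $j$ bounds the damage to the sample for $j$. The sum of the scores is typically $O(\sqrt{n\log n})$ in absolute value, so the average drop is $O(\sqrt{\log n/n})$. Very high bids of $i$ escape this argument, and we handle them by giving $i$ priority.

\subsection{Scores}

For a positive function $\alpha$ on a finite chain and a point $u$, let
\[
a_\alpha=\sum_{w<u}\frac{\alpha(w)}{\alpha(u)},\qquad
b_\alpha=\sum_{w>u}\frac{\alpha(w)}{\alpha(u)},\qquad
\psi(\alpha,u)=\int_0^1\ln\frac{a_\alpha+\xi}{b_\alpha+1-\xi}\,d\xi .
\]
We call $\psi(\alpha,u)$ the \emph{score} of $u$. It is the average of $\ln\frac y{1-y}$ over the interval of quantiles $y$ that $u$ occupies in $\alpha/|\alpha|$, so it is nondecreasing in $u$. If $\alpha\preceq\beta$, then $a_\alpha\ge a_\beta$ and $b_\alpha\le b_\beta$, so $\psi(\alpha,u)\ge\psi(\beta,u)$.

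Let $Z_w$ be independent exponential variables of mean $1$, one for each point of the chain. The \emph{winner} for a positive function $\gamma$ is the point $w$ that minimizes $Z_w/\gamma(w)$.

\begin{lemma}\label{lem:sandwich}
Let $\alpha\preceq\beta$, fix $u$, and put $d=\psi(\alpha,u)-\psi(\beta,u)$ and $P=1/(1+a_\alpha+b_\beta)$.
\begin{enumerate}
\item With probability at least $P$, the point $u$ is the winner simultaneously for all $\gamma$ with $\alpha\preceq\gamma\preceq\beta$.
\item Every such $\gamma$ satisfies $(1-d)\gamma(u)\le P|\gamma|\le\gamma(u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c_w=\alpha(w)/\alpha(u)$ for $w<u$ and $c_w=\beta(w)/\beta(u)$ for $w>u$. Every $\gamma$ in question has $\gamma(w)/\gamma(u)\le c_w$. So $u$ wins for all of them if $Z_w>c_wZ_u$ for all $w\ne u$. This event has probability $1/(1+\sum_wc_w)=P$.

Next, $|\gamma|/\gamma(u)=1+a_\gamma+b_\gamma$ lies between $1+a_\beta+b_\alpha$ and $1/P$. For every $\xi\in(0,1)$,
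\[
\frac{1+a_\beta+b_\alpha}{1+a_\alpha+b_\beta}\ \ge\ \frac{a_\beta+\xi}{a_\alpha+\xi}\cdot\frac{b_\alpha+1-\xi}{b_\beta+1-\xi},
\]
because the left side is the mediant of the two fractions on the right, and both are at most $1$. Taking logarithms and integrating over $\xi$ shows that the left side is at least $e^{-d}\ge1-d$.
\end{proof}

\begin{lemma}\label{lem:conc}
Let $g$ be positive and log-supermodular on a product of at most $n$ finite chains, and draw $w$ with probability proportional to $g$. Let $\psi_q(w)=\psi(g(\cdot,w_{-q}),w_q)$. For every set $I$ of coordinates and every $0<\Lambda\le9n/4$,
\[
\Pr\Big[\Big|\sum_{q\in I}\psi_q(w)\Big|>\Lambda\Big]\le2e^{-\Lambda^2/(9n)} .
\]
\end{lemma}

\begin{proof}
Let $|\lambda|\le\frac12$ and $q\in I$, and condition on $w_{-q}$. The quantile intervals partition $[0,1]$, so Jensen's inequality gives
\[
\E[e^{\lambda\psi_q}\mid w_{-q}]\le\int_0^1\Big(\frac y{1-y}\Big)^\lambda dy=\frac{\pi\lambda}{\sin\pi\lambda}=\prod_{p\ge1}\Big(1-\frac{\lambda^2}{p^2}\Big)^{-1}\le e^{\frac43\cdot\frac{\pi^2}6\lambda^2}\le e^{9\lambda^2/4}.
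\]
As a function of $w_q$, the score $\psi_q$ is nondecreasing. Every other score $\psi_{q'}$ is nonincreasing in $w_q$, because raising $w_q$ raises $g(\cdot,w_{-q'})$ in the order $\preceq$. Oppositely monotone functions of one variable have nonpositive covariance. Hence
\[
\E\Big[\prod_{q'\in I}e^{\lambda\psi_{q'}}\Big]\le e^{9\lambda^2/4}\;\E\Big[\prod_{q'\in I\setminus\{q\}}e^{\lambda\psi_{q'}}\Big].
\]
By induction the left side is at most $e^{9n\lambda^2/4}$. Apply Markov's inequality with $\lambda=\pm2\Lambda/(9n)$.
\end{proof}

\subsection{The Lines of a Bidder}\label{sec:lines}

We may assume that $\varepsilon_n<1$, since otherwise the second-price auction proves the theorem. In particular $n>400$. By Appendix \ref{app:positive}, we may also assume that all values are positive and that $f>0$ on $V$. Set
\[
B=n^3,\qquad\delta=n^{-7},\qquad\Lambda=\sqrt{126\,n\ln n}.
\]
Then $\Lambda<n$ and $e^{-\Lambda^2/(9n)}=n^{-14}$.

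A \emph{line} of bidder $i$ is a profile $v_{-i}$. Let $t^+$ be the successor of $t$ in $V_i\cup\{\infty\}$. Define
\[
h_i(t,v_{-i})=\max_{p\in V_i,\;p\ge t}r_i(p,v_{-i}),\qquad
\mu_i(t,v_{-i})=h_i(t,v_{-i})-h_i(t^+,v_{-i}),
\]
where $h_i(\infty,\cdot)=r_i(\infty,\cdot)=0$. Let $H_i(v_{-i})=h_i(\min V_i,v_{-i})$ be the best revenue from the line. A superscript $j$ denotes summation over $v_j$; for example, $h_i^j(t,v_{-ij})=\sum_{u\in V_j}h_i(t,u,v_{-ij})$.

We will use three simple bounds:
\begin{equation}\label{eq:basic}
0\le\mu_i(v)\le v_if(v),\qquad\sum_{v_{-i}}H_i(v_{-i})\le\opt,\qquad\E[\min(v_i,v_q)]\le\opt\quad(q\ne i).
\end{equation}
For the first, either $\mu_i(t,v_{-i})=0$ or $h_i(t,v_{-i})=r_i(t,v_{-i})$, and in the latter case $\mu_i(t,v_{-i})\le r_i(t,v_{-i})-r_i(t^+,v_{-i})\le tf(t,v_{-i})$. For the second, sell only to bidder $i$. For the third, run a second-price auction between $i$ and $q$.

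The function $\one[t'\ge t]$ is log-supermodular, so by Proposition \ref{prop:closure} the same holds for $r_i$, $h_i$ and $h_i^j$. View the following as functions of a single coordinate $v_q$, $q\ne i$, with the remaining coordinates fixed. For $t\le t'$ in $V_i$,
\begin{equation}\label{eq:order}
\begin{gathered}
f(t,\cdot)\preceq f(t',\cdot),\qquad r_i(t,\cdot)\preceq r_i(t',\cdot),\qquad h_i(t,\cdot)\preceq h_i(t',\cdot),\\
f(t,\cdot)\preceq r_i(t,\cdot)\preceq h_i(t,\cdot).
\end{gathered}
\end{equation}
The last two relations hold because $r_i(t,\cdot)/f(t,\cdot)$ is a sum, and $h_i(t,\cdot)/r_i(t,\cdot)$ is a maximum, of nondecreasing ratios.

The next definition identifies the bids that will get priority when $j$ is the sink.

\begin{definition}
Let $i\ne j$. Bidder $i$ is \emph{$j$-dominant} at $v$ if $v_i\ge Bv_q$ for all $q\notin\{i,j\}$. He is \emph{$j$-extreme} if $h_i^j(v_i,v_{-ij})\le\delta H_i^j(v_{-ij})$. He is \emph{$j$-special} if he is either. Let $\tau_{ij}(v_{-ij})$ be the least value at which he is $j$-special, or $\infty$ if there is none.
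\end{definition}

These properties do not depend on $v_j$. Each is preserved when $v_i$ is raised or another value is lowered. For extremeness this holds because $h_i^j/H_i^j$ is nonincreasing in $v_i$ and, by log-supermodularity, nondecreasing in the other values.

\subsubsection{The Scores Along a Line}

Fix distinct bidders $i,\ell$, and let $S=N\setminus\{i,\ell\}$. Given $v_\ell$, let $T$ be the least element of $V_i$ that is at least $Bv_\ell$, or $\infty$ if there is none. Let $C=\{t\in V_i:t\le T\}$. For $t\in C$ define
\[
g(t,v_{-i})=\begin{cases}t\,f(t,v_{-i})&t<T,\\ h_i(T,v_{-i})&t=T.\end{cases}
\]
Thus the whole tail from $T$ on is represented by a single point, weighted by the best revenue it offers. If $t<T$ then $t\le B\min(t,v_\ell)$. So by \eqref{eq:basic} the total mass of $g$, over all $v_{-i}$ and $t\in C$, is at most $(B+1)\opt$.

For $q,j\in S$ and $t\in C$, let
\[
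\psi_q(t,v_{-i})=\psi\big(g(t,\cdot,v_{-iq}),v_q\big),\qquad
\Psi_j(t,v_{-i})=\sum_{q\in S\setminus\{j\}}\psi_q(t,v_{-i}).
\]
By \eqref{eq:order}, every $\psi_q$ is nonincreasing in $t$. For fixed $t$ and $v_\ell$, the function $g$ is log-supermodular in $v_S$, so $\Psi_j$ is nonincreasing in $v_j$. Applying Lemma \ref{lem:conc} separately for each $t$ and $v_\ell$ gives, for every $j\in S$,
\begin{equation}\label{eq:tail}
\sum_{v_{-i}}\sum_{t\in C}g(t,v_{-i})\,\one\big[|\Psi_j(t,v_{-i})|>\Lambda\big]\le2n^{-14}(B+1)\opt\le4n^{-11}\opt .
\end{equation}
Finally, for $j\in S$ let $\theta_j$ be the largest element of $C$ at which bidder $i$ is not $j$-extreme. It exists because $\min V_i$ is never $j$-extreme, and it does not depend on $v_j$.

Unless stated otherwise, on a line of bidder $i$ we take $\ell$ to be the highest bidder other than $i$. Then for $j\in S$, bidder $i$ is $j$-dominant exactly when $v_i\ge T$. Consequently one of two cases holds:
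\begin{equation}\label{eq:cases}
\text{(I)}\ \ \theta_j=T=\tau_{ij};\qquad\quad
\text{(II)}\ \ \theta_j<T,\ \ \tau_{ij}=\theta_j^+,\ \ h_i^j(\tau_{ij},v_{-ij})\le\delta H_i^j(v_{-ij}).
\end{equation}
In both cases, $s<\tau_{ij}$ implies $s<T$ and $s\le\theta_j$.

\subsection{Outline of the Proof of Theorem \ref{thm:sell}}

The theorem follows from two lemmas, proved in Subsections \ref{sec:typical} and \ref{sec:sink}. The first says that the scores are typical at both ends of the relevant part of a line.

\begin{definition}
A value $t\in V_i$ is \emph{low} on the line $v_{-i}$ if $t<T$ and $\Psi_j(t,v_{-i})>\Lambda$ for some $j\in S$. The line is \emph{bad} if $\Psi_j(\theta_j,v_{-i})<-\Lambda$ for some $j\in S$.
\end{definition}

\begin{lemma}\label{lem:typical}
\leavevmode
\begin{enumerate}
\item Some rule $x$ in the class has $\rev(x)\ge(1-4n^{-8})\opt$ and satisfies $\Delta x_i(t,v_{-i})=0$ whenever $t$ is low on $v_{-i}$.
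\item $\sum_i\sum_{v_{-i}\text{ bad}}H_i(v_{-i})\le4\opt/n$.
\end{enumerate}
\end{lemma}

The second lemma bounds the cost of a sink by the drop in his score. On a line of bidder $i$, let $\theta^*=\max_{j\in S}\theta_j$. For $s\in V_i$ and $j\ne i$, define
\[
\kappa_{ij}(s,v_{-i})=\begin{cases}
0&s\ge\tau_{ij},\\
1&s<\tau_{ij}\text{ and }j=\ell,\\
\min\{1,\ \psi_j(s,v_{-i})-\psi_j(\theta^*,v_{-i})\}&s<\tau_{ij}\text{ and }j\in S.
\end{cases}
\]
Also let $\kappa_{ii}=1$. All these numbers lie in $[0,1]$.

\begin{lemma}\label{lem:sink}
For every rule $x$ in the class and every bidder $j$, some rule in the class always sells and has revenue at least
\[
\sum_i\sum_v\big(1-\kappa_{ij}(v)\big)\,\Delta x_i(v)\,r_i(v)-\Big(\frac3n+n^{-6}\Big)\opt .
\]
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:sell}]
Take $x$ from Lemma \ref{lem:typical}. Consider a line $v_{-i}$ that is not bad and a value $s$ with $\Delta x_i(s,v_{-i})>0$. We claim that
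\[
\sum_{j\in N}\kappa_{ij}(s,v_{-i})\le2\Lambda+3 .
\]
If $s\ge\tau_{ij}$ for all $j\in S$, the sum is at most $2$. Otherwise $s<T$ and $s\le\theta^*$, so $\psi_j(s,v_{-i})\ge\psi_j(\theta^*,v_{-i})$ for every $j\in S$. Choose $j^*\in S$ with $\theta_{j^*}=\theta^*$. Since $s$ is not low and the line is not bad,
\[
\sum_{j\in S\setminus\{j^*\}}\kappa_{ij}(s,v_{-i})\le\Psi_{j^*}(s,v_{-i})-\Psi_{j^*}(\theta^*,v_{-i})\le2\Lambda .
\]
The indices $i,\ell,j^*$ contribute at most $1$ each, which proves the claim.

On a bad line, $x$ earns at most $H_i(v_{-i})$ from bidder $i$. Average Lemma \ref{lem:sink} over $j\in N$. Some rule in the class always sells and has revenue at least
\[
\Big(1-4n^{-8}-\frac{2\Lambda+3}n-\frac4n-\frac3n-n^{-6}\Big)\opt\ \ge\ \Big(1-\frac{2\Lambda+11}n\Big)\opt .
\]
Finally, $2\Lambda/n\le22.5\sqrt{\ln n/n}$ and $11/n\le2.5\sqrt{\ln n/n}$.
\end{proof}

\subsection{Proof of Lemma \ref{lem:typical}}\label{sec:typical}

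The low values form an initial segment of each line, because $\Psi_j$ is nonincreasing in $t$. Take an optimal rule and set $x_i=0$ at all low values. The result is a rule in the same class. Each increment of $x_i$ at a low value $s$ moves to the first value $s'$ that is not low, possibly $s'=\infty$. Per unit of increment, the loss is
\[
r_i(s,v_{-i})-r_i(s',v_{-i})\le s\sum_{s\le t<s'}f(t,v_{-i})\le\sum_{t\text{ low}}g(t,v_{-i}).
\]
The increments on a line sum to at most $1$. Summing \eqref{eq:tail} over the fewer than $n^3$ triples $(i,\ell,j)$ bounds the total loss by $4n^{-8}\opt$. This proves the first part.

For the second part, fix any distinct $i,\ell,j$ and fix $v_{-ij}$, which we omit from the notation. This determines $C$ and $\theta_j$. Let
\[
U=\{u\in V_j:\Psi_j(\theta_j,u)<-\Lambda\}.
\]
Since $\Psi_j$ is nonincreasing in $v_j$, the set $U$ is an upper segment. We have $H_i(\cdot)\preceq h_i(\theta_j,\cdot)$ by \eqref{eq:order}, and $h_i^j(\theta_j)>\delta H_i^j$ by the choice of $\theta_j$. Therefore
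\[
\sum_{u\in U}H_i(u)\le\frac{H_i^j}{h_i^j(\theta_j)}\sum_{u\in U}h_i(\theta_j,u)\le\frac1\delta\sum_{u\in U}\ \sum_{t\in C,\;t\ge\theta_j}g(t,u).
\]
The last step writes $h_i(\theta_j,u)=h_i(T,u)+\sum_{\theta_j\le t<T}\mu_i(t,u)$ and uses \eqref{eq:basic}. Every pair $(t,u)$ in the last sum has $\Psi_j(t,u)\le\Psi_j(\theta_j,u)<-\Lambda$. Now sum over $v_{-ij}$, apply \eqref{eq:tail}, and sum over all triples. Every bad line is counted at least once, so the bad lines have total weight at most $n^3\cdot\delta^{-1}\cdot4n^{-11}\opt=4\opt/n$. \qed

\subsection{Proof of Lemma \ref{lem:sink}}\label{sec:sink}

Fix $x$ and $j$. We say dominant, extreme and special without the prefix $j$. The plan is to build a random rule $z$ for the bidders other than $j$ that ignores $v_j$, turn it into a rule that always sells, and then bound its expected revenue.

Draw the variables $(Z_w)_{w\in V_j}$ once. For each $v_{-j}$, let $\hat u(v_{-j})\in V_j$ be the winner for $f(\cdot,v_{-j})$. For $i\ne j$ define
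\[
y_i(v_{-j})=\begin{cases}
1&v_i\ge\tau_{ij},\\[2pt]
\displaystyle\min_{v_i\le t<\tau_{ij}}x_i\big(t,\ \hat u(t,v_{-ij}),\ v_{-ij}\big)&v_i<\tau_{ij}.
\end{cases}
\]
Bidder $i$ is \emph{blocked} if he is not dominant and some bidder $q\notin\{i,j\}$ is special. Let $z_i=0$ if $i$ is blocked, and $z_i=y_i$ otherwise.

\begin{claim}
For every outcome of the draw, $z$ is an allocation rule for the bidders in $N\setminus\{j\}$. It is deterministic if $x$ is.
\end{claim}

\begin{proof}
The function $y_i$ is nondecreasing in $v_i$. A bidder who is not blocked stays so when he raises his bid, since this preserves his own dominance and cannot make another bidder special. So $z_i$ is nondecreasing in $v_i$.

At most one bidder is dominant, and if there is one then all the others are blocked. If nobody is dominant but some bidder is special, then all the others are blocked as well. If nobody is special, then $z_i(v_{-j})\le x_i(\hat u(v_{-j}),v_{-j})$ for every $i\ne j$. In all cases $\sum_iz_i\le1$. The last assertion is clear.
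\end{proof}

\begin{claim}\label{cl:prices}
Some rule $x'$ always sells and has revenue at least $\sum_{i\ne j}\sum_vz_i(v_{-j})\mu_i(v)$. It is deterministic if $z$ is.
\end{claim}

\begin{proof}
Let $\pi_i(t,v_{-i})$ be the largest maximizer of $r_i(p,v_{-i})$ over $p\ge t$. It is nondecreasing in $v_j$, because $r_i(p,\cdot)/r_i(p',\cdot)$ is nondecreasing in $v_j$ whenever $p>p'$. Put
\[
x'_i(v)=\sum_{t\in V_i}\Delta z_i(t,v_{-ij})\,\one[\pi_i(t,v_{-i})\le v_i]\quad(i\ne j),\qquad x'_j=1-\sum_{i\ne j}x'_i .
\]
For $i\ne j$ we have $x'_i\le z_i$, and $x'_i$ is nondecreasing in $v_i$ and nonincreasing in $v_j$. So $x'_j$ is nonnegative and nondecreasing in $v_j$. Bidder $j$ pays a nonnegative amount. The revenue from bidder $i\ne j$ is $\sum_v\Delta z_i(v_{-j})h_i(v)$, which equals $\sum_vz_i(v_{-j})\mu_i(v)$ by summation by parts.
\end{proof}

Next we show that blocking costs little.

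\begin{claim}\label{cl:block}
$\sum_{i\ne j}\sum_v\big(y_i(v_{-j})-z_i(v_{-j})\big)\mu_i(v)\le3\opt/n$.
\end{claim}

\begin{proof}
By \eqref{eq:basic} it suffices to bound $\sum_{i\ne j}\E\big[v_i\one[i\text{ is blocked}]\big]$. If $i$ is blocked, then one of the following events occurs for some $q\notin\{i,j\}$. We bound the expectation of $v_i$ on each.

\emph{Bidder $q$ is dominant.} Then $v_q\ge Bv_i$. Offering $q$ the price $Bv_i$ earns at most $\opt$, so the contribution is at most $\opt/B$.

\emph{Bidder $q$ is extreme and $v_i<Bv_q$.} Fix $v_{-qj}$, and let $t$ be the least value of $q$ at which the event occurs, if any. The event is then $v_q\ge t$, and it contributes at most $B\,r_q^j(t,v_{-qj})\le B\delta H_q^j(v_{-qj})$. Summing over $v_{-qj}$ gives at most $B\delta\,\opt$.

\emph{Bidder $q$ is extreme and $v_i<Bv_{q'}$ for some $q'\notin\{i,j,q\}$.} Fix $v_{-qj}$, let $F$ be its probability, and let $t$ be the least extreme value of $q$, if any. Separating the prices below $t$ from the rest gives
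\[
H_q^j\le tF+h_q^j(t)\le tF+\delta H_q^j .
\]
Thus $H_q^j\le2tF$, and $r_q^j(t)\le\delta H_q^j\le2\delta tF$. In other words, given $v_{-qj}$, bidder $q$ is extreme with probability at most $2\delta$. On the event we have $v_i\le B\min(v_i,v_{q'})$, and this bound is determined by $v_{-qj}$. By \eqref{eq:basic}, the contribution is at most $2B\delta\,\opt$ for each $q'$.

The total is at most $(n^2/B+2n^3B\delta)\opt=3\opt/n$.
\end{proof}

It remains to compare $y$ with $x$. In the next claim, fix $i\ne j$ and $v_{-ij}$, and omit both from the notation. Functions now take the arguments $t\in V_i$ and $u\in V_j$. We write $\tau=\tau_{ij}$ and $\kappa=\kappa_{ij}$, and the expectation is over the draw.

\begin{claim}\label{cl:compare}
$\displaystyle\E\sum_ty(t)\mu^j(t)\ \ge\ \sum_{s,u}\big(1-\kappa(s,u)\big)\Delta x(s,u)\,r(s,u)-\delta H^j$.
\end{claim}

\begin{proof}
For $s<\tau$, let $A_{s,u}$ be the event that $\hat u(t)=u$ for all $t$ with $s\le t<\tau$. For every $t<\tau$,
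\begin{equation}\label{eq:ylower}
1\ \ge\ y(t)\ \ge\ \sum_u\sum_{s\le t}\Delta x(s,u)\,\one[A_{s,u}].
\end{equation}
Indeed, if $A_{s,u}$ occurs for some $s\le t$, then $u=\hat u(t)$ and $y(t)=x(t,u)$, so the sum is at most $y(t)$. Multiply \eqref{eq:ylower} by $\mu^j(t)\ge0$, sum over $t<\tau$, and use $y(t)=1$ for $t\ge\tau$. This gives
\[
\E\sum_ty(t)\mu^j(t)\ge h^j(\tau)+\sum_u\sum_{s<\tau}\Delta x(s,u)\Pr[A_{s,u}]\big(h^j(s)-h^j(\tau)\big).
\]
On the other side, $r(s,u)\le h(\tau,u)$ for $s\ge\tau$, and $\sum_s\Delta x(s,u)\le1$. Hence
\[
\sum_{s,u}\Delta x(s,u)r(s,u)\le h^j(\tau)+\sum_u\sum_{s<\tau}\Delta x(s,u)\big(r(s,u)-h(\tau,u)\big).
\]
So $\sum_{s,u}\Delta x(s,u)r(s,u)-\E\sum_ty(t)\mu^j(t)\le\sum_u\sum_{s<\tau}\Delta x(s,u)L(s,u)$, where
\[
L(s,u)=r(s,u)-h(\tau,u)-\Pr[A_{s,u}]\big(h^j(s)-h^j(\tau)\big).
\]
By \eqref{eq:ylower} at the last value below $\tau$, we have $\sum_u\sum_{s<\tau}\Delta x(s,u)\Pr[A_{s,u}]\le1$. It therefore suffices to prove, for $s<\tau$, that
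\begin{equation}\label{eq:L}
L(s,u)\le\kappa(s,u)\,r(s,u)+\Pr[A_{s,u}]\,\delta H^j .
\end{equation}

This is immediate if $\kappa(s,u)=1$. Otherwise consider the line $(u,v_{-ij})$, with its $\ell$, $T$, $g$ and $\theta^*$. We have $j\in S$. Apply Lemma \ref{lem:sandwich} at the point $u$ to the functions $\alpha=g(s,\cdot)$ and $\beta=g(\theta^*,\cdot)$ on $V_j$. Its parameter $d$ equals $\kappa(s,u)$. Every $t$ with $s\le t<\tau$ satisfies $t<T$ and $t\le\theta^*$, so $\alpha\preceq f(t,\cdot)\preceq\beta$ by \eqref{eq:order}. Hence $\Pr[A_{s,u}]\ge P$. We treat the two cases of \eqref{eq:cases} separately.

In case (I) we have $\theta^*=T=\tau$, so $\beta=h(\tau,\cdot)$. By \eqref{eq:order}, $\alpha\preceq r(s,\cdot)\preceq\beta$. Lemma \ref{lem:sandwich}, with $\gamma=\beta$ and with $\gamma=r(s,\cdot)$, gives
\[
P\,h^j(\tau)\le h(\tau,u),\qquad P\,h^j(s)\ge P\,r^j(s)\ge(1-d)\,r(s,u).
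\]
Since $h^j(s)\ge h^j(\tau)$, it follows that
\[
L(s,u)\le r(s,u)-h(\tau,u)-P\big(h^j(s)-h^j(\tau)\big)\le d\,r(s,u).
\]

In case (II) we have $h^j(\tau)\le\delta H^j$. Let $\gamma=s\sum_{s\le t<\tau}f(t,\cdot)$. Every summand lies between $\alpha$ and $\beta$ in the order $\preceq$, so $\gamma$ does too. Moreover, $\gamma(u)\le r(s,u)\le\gamma(u)+h(\tau,u)$ and $|\gamma|\le h^j(s)$. By Lemma \ref{lem:sandwich},
\[
L(s,u)\le\gamma(u)-P|\gamma|+\Pr[A_{s,u}]\,h^j(\tau)\le d\,r(s,u)+\Pr[A_{s,u}]\,\delta H^j .
\]
This proves \eqref{eq:L} in both cases.
\end{proof}

Sum Claim \ref{cl:compare} over $v_{-ij}$ and $i\ne j$. By \eqref{eq:basic}, the terms $\delta H^j$ add up to at most $n\delta\,\opt=n^{-6}\opt$. Together with Claims \ref{cl:prices} and \ref{cl:block}, and since $\kappa_{jj}=1$, this shows that the expected revenue of $x'$ is at least the bound in Lemma \ref{lem:sink}. Some outcome of the draw attains at least the expectation. \qed

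\appendix

\section{Missing Proofs}

\subsection{Reduction to Positive Distributions}\label{app:positive}

Identify each $V_i$ with an interval of integers, preserving the order. For $\rho\in(0,1)$, let $f_\rho(v)$ be proportional to $\sum_wf(w)\prod_i\rho^{(v_i-w_i)^2}$. The kernel $\rho^{(a-b)^2}$ is log-supermodular in $(a,b)$, so $f_\rho$ is affiliated by Proposition \ref{prop:closure}. It is positive, and it tends to $f$ as $\rho\to0$. Also add $\rho$ to all the actual values.

The rules in the class form a compact set that does not depend on $\rho$, and so do those that always sell. Revenue is jointly continuous in the rule, the values and the distribution. Both optimal revenues therefore converge as $\rho\to0$, and Theorem \ref{thm:sell} passes to the limit.

\subsection{Proof of Proposition \ref{prop:extra}}

\paragraph{Part 1.} Conditioning on a cell preserves the assumption. By the proof of Theorem \ref{thm:look}, it suffices to find, in a market of $k$ bidders, a rule that always sells and loses at most a $\frac{D+1}k$ fraction of the revenue.

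Let $x$ be optimal. For a bidder $j$, let $\Gamma$ be the set of other bidders who share a factor with him. The conditional law $\nu$ of $v_j$ given $v_{-j}$ depends only on $v_\Gamma$. Let $\hat u(v_\Gamma)$ be the quantile of $\nu(\cdot\mid v_\Gamma)$ at a uniformly random level that is drawn once. Give each $i\notin\Gamma\cup\{j\}$ the allocation $x_i(\hat u(v_\Gamma),v_{-j})$, give nothing to $\Gamma$, and give the remainder to $j$. This is an allocation rule, and it is deterministic if $x$ is.

For $i\notin\Gamma\cup\{j\}$ we have $\nu(u\mid v_\Gamma)\,r_i^j(v_{-j})=r_i(u,v_{-j})$, so the expected revenue from $i$ is the same as under $x$. Each bidder belongs to $\Gamma\cup\{j\}$ for at most $D+1$ choices of $j$. Average over $j$.

\paragraph{Part 2.} Each of $k$ bidders independently has value $1/\rho$ with probability $\rho$, and value $1$ otherwise. One more bidder has the fixed value $1-\rho$. Offer the first $k$ bidders the price $1/\rho$ in turn, and sell to the last bidder if all refuse. The revenue tends to $k+1$ as $\rho\to0$.

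Now consider any rule for the first $k$ bidders, and let $a_i=x_i(1,\dots,1)$. The total payment is $\sum_ia_i$ at the all-ones profile. It is at most $2+(1-a_i)/\rho$ when only bidder $i$ has the high value. The other profiles contribute $O(k^2\rho)$ in expectation. The revenue is thus at most $\sum_ia_i+\sum_i(1-a_i)+O(k^2\rho)=k+O(k^2\rho)$.

\paragraph{Part 3.} By \cite[Theorem 3.1]{DU} and its construction, there is a countably supported distribution $f$ over $k+1$ values in a bounded interval $[0,M]$, on which auctions that sell only to the top $k$ bidders have ratio below $\frac e{e+1}+\frac\varepsilon2$. For $\rho\le\frac18$, draw from $f$ with probability $\rho$, output $(M,\dots,M)$ with probability $4\rho^2$, and otherwise output the zero profile.

An increasing event whose probability is neither $0$ nor $1$ contains $(M,\dots,M)$ and omits the zero profile. Its probability is therefore at most $\rho+4\rho^2\le2\rho$. Any two such events occur together with probability at least $4\rho^2$, so the distribution is associated. The revenue of every auction is $\rho$ times its revenue under $f$, plus at most $4\rho^2M$. The ratio therefore tends to the ratio for $f$ as $\rho\to0$. \qed

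\end{document}
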